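\documentclass{amsart}
\usepackage{amsmath}
\usepackage{amsfonts}
\usepackage{amssymb}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{definition}{Definition}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem{remark}{Remark}
\numberwithin{equation}{section}

\newcommand{\T}{\mathbb{T}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\rot}{\operatorname{rot}}
\newcommand{\Cor}{\operatorname{Cor}}

\begin{document}
\title[Minimality, mixing, intertwined twists]{Minimality, mixing and intertwined twists on the two torus}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct a $C^\infty$ area preserving diffeomorphism of the two torus which is minimal, uniquely ergodic and mixing. Smooth systems with these properties were known in dimension three, while no smooth flow on the two torus has them. The map is a limit of integrable twists which act alternately in two directions and whose translation parts have intertwined denominators.

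Such maps are dense in the closure of the conjugates of translations. They can be chosen with purely singular spectrum, and with a totally irrational rotation vector which is approximated by rationals as fast as one wishes. In particular the rigidity of Liouville pseudo-rotations of the disc does not extend to the torus.
\end{abstract}

\maketitle

\section{Introduction and statement of results}

Let $f$ be a diffeomorphism of a compact manifold, preserving a smooth probability measure $\mu$. It is \emph{minimal} if all its orbits are dense, \emph{uniquely ergodic} if $\mu$ is its only invariant probability measure, and \emph{mixing} if
\begin{equation*}
\lim_{t\to\infty}\int A\cdot B\circ f^{t}\,d\mu=\int A\,d\mu\int B\,d\mu
\qquad\text{for all }A,B\in L^2(\mu).
\end{equation*}
Hyperbolicity, the usual source of mixing, creates periodic orbits and so destroys the first two properties. Systems which have some of these properties, and no hyperbolicity, have been obtained in several ways:

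\begin{itemize}
\item Flows on surfaces. Kochergin \cite{Ko2} constructed smooth mixing area preserving flows on $\T^2$, and some of them have countable Lebesgue spectrum \cite{FFK}. The mixing is produced by a fixed point. This cannot be avoided: a smooth area preserving flow on $\T^2$ without fixed points is never mixing \cite{Ko1}.

\item Flows in dimension three. The time one map of the horocycle flow of a compact hyperbolic surface has all three properties. Fayad \cite{F1} obtained them on $\T^3$ by reparametrizing a translation flow with a special Liouville direction. He later gave smooth mixing flows on $\T^3$ with purely singular spectrum \cite{F2}.

\item Approximation by conjugation. Limits of conjugates of translations include minimal, uniquely ergodic and weakly mixing maps of $\T^2$ (see \cite{AK,FH,FK}, and \cite{KK} for a further property resembling mixing). The generic limit is \emph{rigid}, which means that a sequence of its iterates tends to the identity. Hence it is not mixing.
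\end{itemize}

No homeomorphism of the circle is mixing. So the remaining dimension is two, and the question is \emph{whether a smooth area preserving diffeomorphism of $\T^2$ can be both minimal and mixing}. A related question, discussed by Fayad and Katok \cite{FK} with particular attention to the disc, is whether a limit of conjugates of rotations of a surface can be mixing.

On the disc the known results are negative. Bramham \cite{Br} proved that smooth pseudo-rotations with sufficiently Liouville rotation number are rigid. Avila, Fayad, Le Calvez, Xu and Zhang \cite{AFLXZ} extended this to all non-Brjuno rotation numbers. Wang and Zhang \cite{WZ} proved rigidity theorems for pseudo-rotations of $\T^2$, under an additional hypothesis on the deviations from the mean motion.

On the positive side, the closest result we know is an example announced by Avila and reported in \cite{Koc}. It is a smooth minimal diffeomorphism of $\T^2$ whose rotation set is a nontrivial segment. Kocsard \cite{Koc} proved that such a map is topologically mixing. It cannot be uniquely ergodic. We have not seen Avila's construction, and we know of no earlier proof that a minimal surface diffeomorphism can be mixing with respect to area.

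\bigskip
We answer both questions for the torus. Let $\cA$ be the $C^\infty$ closure of the set of maps $HRH^{-1}$, where $R$ is a translation of $\T^2$ and $H$ is a smooth area preserving diffeomorphism. We prove (see Theorem \ref{thm:main}):

\bigskip\noindent\textbf{Theorem A.} \textit{There is a $C^\infty$ area preserving diffeomorphism of $\T^2$ which is minimal, uniquely ergodic and mixing. The diffeomorphisms with these properties contain a dense subset of $\cA$.}\bigskip

These maps have zero topological entropy, because a smooth surface diffeomorphism with positive entropy has periodic points \cite{Ka}. Their spectrum can be very different from that of the flows in \cite{FFK}. The next result (see Theorem \ref{thm:sing}) brings the phenomenon of \cite{F2} down to dimension two.

\bigskip\noindent\textbf{Theorem B.} \textit{The maps of Theorem A can be chosen with purely singular spectrum.}\bigskip

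Being uniquely ergodic and homotopic to the identity, our maps are pseudo-rotations: all orbits have the same rotation vector. We show that no Liouville condition on this vector forces rigidity (see Theorem \ref{thm:rot}).

\bigskip\noindent\textbf{Theorem C.} \textit{Let $\psi:\mathbb{N}\to(0,\infty)$ be any function. The maps of Theorems A and B can be chosen with a rotation vector $r=(\alpha,\alpha')$ such that $1,\alpha,\alpha'$ are rationally independent and}
\begin{equation*}
\operatorname{dist}(Dr,\Z^2)<\psi(D)\qquad\textit{for infinitely many }D\in\mathbb{N}.
\end{equation*}

\bigskip
The starting point is the idea used by Galatolo and Peterlongo \cite{GP} to obtain long hitting times on $\T^2$. One coordinate alone gives the desired estimate only on certain windows of scales. If the denominators of the two coordinates are intertwined, the two families of windows overlap and cover all small scales. Such pairs of frequencies go back to Yoccoz \cite{Y}. In \cite{F1} they produce two kinds of stretching which take turns, both directed along the third coordinate.

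On $\T^2$ there is no third coordinate, so each direction has to be stretched along the other. A vertical twist mixes along vertical circles. To make it more nearly ergodic we add a horizontal drift of speed $1/N$. But the drift undoes the twist after a time of order $N$, and the usual way of adding a horizontal twist, by conjugation, acts much later than that. This leaves a gap between the windows.

We close the gap by giving the vertical twist a \emph{plateau}, a thin strip on which it is a rational translation. Inside the plateau we can make the speed of the drift depend on the height, by a proportion which is independent of $N$. So the horizontal twist acts from the first crossing of the plateau onwards, and the vertical twist acts until then. The new map is again an integrable twist with a plateau, with the two directions exchanged, and the procedure can be repeated.

\bigskip
The plan of the paper is the following. Section \ref{sec:basic} fixes the notation. In Section \ref{sec:twist} we define twists and the perturbation which exchanges the directions. In Section \ref{sec:windows} we estimate its correlations at all large times, and we describe its invariant measures. Section \ref{sec:limit} contains the induction proving Theorem A, and Section \ref{sec:spec} contains the proofs of Theorems B and C. An elementary fact on oscillatory integrals is proved in the Appendix.

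\section{Diffeomorphisms and rotation vectors: basic facts}\label{sec:basic}

We write $\T=\R/\Z$ and $e(z)=\exp(2\pi iz)$. The Lebesgue measure on $\T^2$ is $\mu$, and the measure of a set $P\subset\T$ is $|P|$. We write $\nu(B)$ for $\int B\,d\nu$, and $R_v$ for the translation by $v$. For a function $B$ on $\T^2$ we put
\begin{equation*}
\overline B(x,y)=\int_\T B(x,y')\,dy'.
\end{equation*}

Let $\cD$ be the group of all $C^\infty$ diffeomorphisms of $\T^2$ preserving $\mu$. We fix a complete metric on $\cD$ which gives the $C^\infty$ topology. The action of $H\in\cD$ on homology is denoted by $L_H\in GL_2(\Z)$. The set $\cA$ is the closure of $\{HR_vH^{-1}:H\in\cD,\ v\in\R^2\}$. It is invariant under conjugation in $\cD$, and its elements are homotopic to the identity.

\begin{definition}
If $f\in\cD$ is homotopic to the identity and $F$ is a lift of $f$ to $\R^2$, the \emph{rotation vector} of $f$ is
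\begin{equation*}
\rot(f)=\int_{\T^2}(F-\mathrm{id})\,d\mu \pmod{\Z^2}.
\end{equation*}
\end{definition}

This vector depends continuously on $f$. A lift of $H$ is the sum of $L_H$ and a periodic map, which gives
\begin{equation}\label{eq:rotconj}
\rot(HfH^{-1})=L_H\rot(f).
\end{equation}
If $f$ is uniquely ergodic, then $(F^t-\mathrm{id})/t$ converges uniformly to a representative of $\rot(f)$.

\begin{lemma}\label{lem:open}
For $U\in L^2(\mu)$ and $t\in\Z$, the map $f\mapsto U\circ f^t$ is continuous from $\cD$ to $L^2(\mu)$. For a continuous function $B$ and $\epsilon>0$, the following condition on $f\in\cD$ is open: $|\nu(B)-\mu(B)|<\epsilon$ for every $f$-invariant probability measure $\nu$.
\end{lemma}

\begin{proof}
The first statement is clear for continuous $U$, and it extends to $L^2$ because composition with $f$ is an isometry. For the second, if $f_j\to f$ and $\nu_j$ is $f_j$-invariant, then every weak limit of the $\nu_j$ is $f$-invariant. So the complementary condition is closed.
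\end{proof}

\section{Twists, plateaus and exchange of directions}\label{sec:twist}

\begin{definition}
Let $q$ be a positive integer. A \emph{$q$-profile} is a $C^\infty$ function $w:\T\to[0,\infty)$ of period $1/q$ such that, for some $0<c<1/(2q)$, we have $w=0$ on $[-c,c]$, while on $(c,1/q-c)$ the function $w$ is positive and has exactly one critical point. The set $P=\{w=0\}$ is the \emph{plateau}. The components of its complement, in $\T$ or in $\R$, are the \emph{gaps}.
\end{definition}

There are $q$-profiles with any prescribed value of $|P|$ in $(0,1)$.

\begin{definition}
A \emph{twist} is a map
\begin{equation}\label{eq:twist}
g(x,y)=(x+a,\ y+b+w(x)),
\end{equation}
where $w$ is a $q$-profile with $\int w\in\Q$, and $a\in\frac1q\Z$, $b\in\Q$.
\end{definition}

\begin{lemma}\label{lem:twist}
Every twist belongs to $\cA$ and has a rational rotation vector. For every $p\in(0,1)$, every translation is a limit of twists whose plateau has measure $p$.
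\end{lemma}

\begin{proof}
In (\ref{eq:twist}) approximate $a$ by an irrational $a_1$, and $w$ by a trigonometric polynomial $w_1$. The equation $\phi(x+a_1)-\phi(x)=w_1(x)-\int w_1$ has a smooth solution. Then $(x,y)\mapsto(x,y+\phi(x))$ conjugates a translation to the approximating map. Hence $g\in\cA$. Clearly $\rot(g)=(a,b+\int w)$. For the last statement, approximate the translation by a rational one and add a small multiple of a profile.
\end{proof}

For the rest of this section and in the next one we fix a twist (\ref{eq:twist}) with $p=|P|\le1/2$, and a number $\delta\in(0,1/2)$. We put $R=R_{(a,b)}$ and make the following choices.

\begin{itemize}
\item An integer $q'>q$ which is a multiple of $q$ and satisfies $q'b\in\Z$. Thus $R^{q'}=\mathrm{id}$.
\item A smooth function $\chi\ge0$ on $\T$, of period $1/q$, supported in the interior of $P$, with $\int\chi=1$.
\item A $q'$-profile $u$ whose plateau $P'$ has measure $\delta$. Multiplying $u$ by a small constant, we assume that $\int u\in\Q$ and $\|\chi\|_\infty\|u\|_\infty\le p$.
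\end{itemize}
Define
\begin{equation*}
\tau_0=1+\int u,\qquad \tau(y)=\tau_0-u(y),\qquad \rho(x,y)=1+\chi(x)(\tau(y)-1).
\end{equation*}
Then $\int\tau=1$, $|\tau-1|\le p$ and $|\rho-1|\le p$. Let $\Phi^s$ be the flow of the horizontal vector field $\rho^{-1}\partial_x$. It preserves the measure $\rho\mu$, and its orbit at height $y$ has period $\int\rho(x,y)\,dx=\tau(y)$. The diffeomorphism
\begin{equation*}
V(x,y)=\Big(x,\ y+\chi(x)\int_0^y(\tau-1)\Big)
\end{equation*}
has Jacobian $\rho$, so it sends $\rho\mu$ to $\mu$. We put $Y=V_*(\rho^{-1}\partial_x)$. For $x$ outside the support of $\chi$ we have $\rho=1$, $V=\mathrm{id}$ and $Y=\partial_x$.

Let $\Omega(x)=\int_0^xw$. We call a positive integer $N$ \emph{admissible} if $N\int w\in q\Z$. There are arbitrarily large admissible integers, and $N$ will always denote one of them. The function $N\Omega$ has period $1/q$ modulo $1$ and takes integer values on $P$. Therefore
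\begin{equation*}
h_N(x,y)=(x,\ y+N\Omega(x))
\end{equation*}
is an element of $\cD$ which is the identity on $P\times\T$. The maps $h_N$, $V$ and $\Phi^s$ commute with the translations by $(1/q,0)$ and $(0,1/q')$, and hence with $R$. Our perturbation of $g$ is
\begin{equation}\label{eq:gN}
g_N=R\circ K_N\circ\Phi^{1/N}\circ K_N^{-1},\qquad\text{where } K_N=h_N\circ V.
\end{equation}
Since $K_N$ sends $\rho\mu$ to $\mu$, we have $g_N\in\cD$.

\begin{proposition}\label{prop:close}
The map $g_N$ is the composition of $R$ with the time one map of the vector field
\begin{equation*}
X_N=w(x)\,\partial_y+\frac1N\,Y .
\end{equation*}
In particular $g_N\to g$ in $\cD$ as $N\to\infty$. Moreover $\rot(g_N)=\rot(g)+(1/N,0)$.
\end{proposition}

\begin{proof}
We have to show that $(h_N)_*(Y/N)=X_N$. Over the interior of $P$ we have $h_N=\mathrm{id}$ and $w=0$, so the identity holds. Outside the support of $\chi$ we have $Y=\partial_x$, and $(h_N)_*(\partial_x/N)=\partial_x/N+w\,\partial_y$. These two open sets cover $\T^2$. The convergence follows because $Y$ does not depend on $N$.

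The flow of $X_N$ preserves $\mu$, so $\rot(g_N)=(a,b)+\int X_N\,d\mu$. Finally $\int Y\,d\mu=\int\partial_xV\,d\mu=(1,0)$.
\end{proof}

\begin{proposition}\label{prop:swap}
There is $G_N\in\cD$, with $L_{G_N}(1,0)=(0,1)$, such that $G_N^{-1}g_NG_N$ is a twist. Its profile is a $q'$-profile whose plateau has measure in $[\delta,2\delta]$, and its translation part is
\begin{equation}\label{eq:newab}
\Big(b,\ a+\frac1{N\tau_0}\Big).
\end{equation}
\end{proposition}

\begin{proof}
We use action and angle coordinates for $\Phi$. Put
\begin{equation*}
I(y)=\int_0^y\tau,\qquad\theta(x,y)=\frac1{\tau(y)}\int_0^x\rho(x',y)\,dx',\qquad W(x,y)=(I(y),\theta(x,y)).
\end{equation*}
Then $W$ is a diffeomorphism of $\T^2$, homotopic to the exchange of coordinates. Its Jacobian has absolute value $\rho$. Hence $G_N=K_NW^{-1}$ belongs to $\cD$, and $L_{G_N}(1,0)=L_{K_N}(0,1)=(0,1)$.

The periodicity of $\rho$ and $\tau$ gives $WRW^{-1}=R_{(b,a)}$. The flow $\Phi^s$ fixes $I$ and adds $s/\tau(y)$ to $\theta$. Therefore
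\begin{equation*}
G_N^{-1}g_NG_N(x,y)=\Big(x+b,\ y+a+\frac1{N\tau_0}+\tilde w(x)\Big),
\end{equation*}
where $\tilde w$ is defined by
\begin{equation*}
\tilde w(I(y))=\frac1N\Big(\frac1{\tau_0-u(y)}-\frac1{\tau_0}\Big).
\end{equation*}
The map $I$ is a circle diffeomorphism commuting with the translation by $1/q'$, and $I(y)=\tau_0y$ on the component of $P'$ containing $0$. So $\tilde w$ is a $q'$-profile. Its plateau $I(P')$ has measure $\tau_0\delta\in[\delta,2\delta]$. Finally $b\in\frac1{q'}\Z$, $\tau_0\in\Q$, and
\begin{equation*}
\int\tilde w=\int\tilde w(I(y))\,\tau(y)\,dy=\frac1N\Big(1-\frac1{\tau_0}\Big)\in\Q .
\end{equation*}
\end{proof}

\begin{remark}
By (\ref{eq:newab}), when the construction is repeated the two components of the translation part are modified in turn. Each new denominator can be made arbitrarily large with respect to the last denominator of the other component. This is the intertwining of \cite{GP,Y}. The translation $R$ is needed to make the fast motion vanish on the plateau. It changes at every step, so the construction does not produce a flow and does not contradict \cite{Ko1}.
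\end{remark}

\section{Correlations and invariant measures of the perturbed twist}\label{sec:windows}

The main result of this section says that $g_N$ mixes along the vertical circles, up to an error controlled by the two plateaus. It is essential that no relation is imposed between $N$ and the time $t$.

\begin{theorem}\label{thm:windows}
Let $A,B$ be continuous functions on $\T^2$ with $|A|,|B|\le1$. Then
\begin{equation*}
\limsup_{\min(N,t)\to\infty}\ \Big|\int A\cdot(B-\overline B)\circ g_N^{\,t}\,d\mu\Big|\le4p+2\delta .
\end{equation*}
\end{theorem}

We divide the orbits into two classes. For those which have not yet crossed the plateau we integrate in $x$ and use the twist $w$. For the others we integrate in $y$ and use the variation of the period $\tau$.

Throughout we put $s=t/N$, so that $g_N^{\,t}=R^tK_N\Phi^sK_N^{-1}$. We write $\Phi^s(x,y)=(x_s,y)$, where for $x\in\R$ the number $x_s\ge x$ is defined by
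\begin{equation*}
\int_x^{x_s}\rho(x',y)\,dx'=s .
\end{equation*}
Suppose that $x$ lies in a gap $J\subset\R$ of $w$, and put $J_n=J+n/q$. For $\xi\in J_n$ we have $\int_x^\xi\chi=n/q$, so $\int_x^\xi\rho=\xi-x+n(\tau(y)-1)/q$. Since $\rho>0$, it follows that for every $n\ge0$
\begin{equation}\label{eq:cross}
x_s\in J_n\iff x+s-\frac nq(\tau(y)-1)\in J_n ,
\end{equation}
and in this case the two numbers are equal.

In the two lemmas below, $\alpha$ and $\beta$ are continuous functions on $\T$ vanishing on $P$, and $l$ is a nonzero integer. We put
\begin{equation*}
\beta_N(x)=\beta(x)\,e(lN\Omega(x)).
\end{equation*}
This function has period $1$.

\begin{lemma}[Before the first crossing]\label{lem:before}
Let $E_s$ be the set of $x\in[0,1]$ such that $x$ and $x+s$ lie in the same gap of $w$ in $\R$. Then
\begin{equation*}
\lim_{\min(N,t)\to\infty}\int_{E_s}\alpha(x)\,e(-lN\Omega(x))\,\beta_N(x+s)\,dx=0 .
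\end{equation*}
\end{lemma}

\begin{proof}
The set $E_s$ is empty if $s\ge1/q$. So it is enough to consider sequences $N_j,t_j\to\infty$ for which $s_j=t_j/N_j$ converges to some $s_*\in[0,1/q]$. We have
\begin{equation*}
N\big(\Omega(x+s)-\Omega(x)\big)=t\,\phi_s(x),\qquad\phi_s(x)=\int_0^1w(x+\sigma s)\,d\sigma .
\end{equation*}
The integral in the statement is thus $\int_0^1A_{s}(x)\,e(lt\phi_{s}(x))\,dx$, with $A_s(x)=1_{E_s}(x)\alpha(x)\beta(x+s)$. Along our sequence $\phi_{s_j}\to\phi_{s_*}$ in $C^1$, and $A_{s_j}\to A_{s_*}$ in $L^1$. By Proposition \ref{prop:osc} in the Appendix, it suffices to check that $\phi_{s_*}'$ has finitely many zeros in $E_{s_*}$.

If $s_*=0$, then $\phi_{s_*}'=w'$, which has one zero in each gap. If $s_*>0$, then $s_*\phi_{s_*}'(x)=w(x+s_*)-w(x)$. Let $m$ be the critical point of $w$ in the gap containing $x$ and $x+s_*$. The difference can vanish only if $x<m<x+s_*$, and on this range it is strictly decreasing in $x$. So again there is at most one zero in each gap.
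\end{proof}

\begin{lemma}[After the first crossing]\label{lem:after}
Fix $x$ in a gap $J$. For $z\in[1/2,3/2]$ put
\begin{equation*}
\Xi_{N,s,x}(z)=\sum_{n\ge1}(\beta_N1_{J_n})\Big(x+s-\frac nq(z-1)\Big).
\end{equation*}
Then $|\Xi_{N,s,x}|\le2\|\beta\|_\infty$. Moreover, for every $\Gamma\in L^1([1/2,3/2])$,
\begin{equation*}
\lim_{N\to\infty}\ \sup_{s\ge0}\Big|\int\Gamma(z)\,\Xi_{N,s,x}(z)\,dz\Big|=0 .
\end{equation*}
\end{lemma}

\begin{proof}
The $n$-th term vanishes unless $x+s-nz/q\in J$. The length of $J$ is less than $1/q$, and $z\ge1/2$. So at most two terms are nonzero at a given $z$, which proves the bound.

The same condition implies $|nz-qs|<1$. Hence only the integers $n\ge1$ with
\begin{equation*}
\tfrac23(qs-1)<n<2(qs+1)
\end{equation*}
contribute. The sum of their reciprocals is at most $9$: if $qs\le2$ they are less than $6$, and otherwise they lie between $qs/3$ and $3qs$.

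Let $\epsilon_N$ be the supremum of $|\int_S\beta_N|$ over all intervals $S$ of length at most $1$. We have $\Omega'=w\ne0$ wherever $\beta\neq0$. By Proposition \ref{prop:osc}, the primitives $\int_0^\xi\beta_N$ tend to zero for every $\xi$. They are uniformly Lipschitz, so they tend to zero uniformly on $[0,2]$. By periodicity, $\epsilon_N\to0$.

An affine change of variable shows that the integral of the $n$-th term over any interval $[z_1,z_2]$ is at most $q\epsilon_N/n$ in absolute value. Therefore
\begin{equation*}
\Big|\int_{z_1}^{z_2}\Xi_{N,s,x}(z)\,dz\Big|\le9q\,\epsilon_N\qquad\text{for all }s\ge0 .
\end{equation*}
This proves the statement for step functions $\Gamma$. The general case follows by density and the uniform bound.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:windows}]
Let $Z_s$ be the set of $(x,y)$ such that $x\notin P$, $y\in P'$, and $x_s$ is not in the same gap of $\R$ as $x$. Since $\rho=1$ on $Z_s$, we have $\mu(K_NZ_s)\le\delta$. Consider the bilinear forms
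\begin{equation*}
\Lambda_{N,t}(A_0,B_0)=\int_{\T^2\setminus K_NZ_s}A_0\cdot B_0\circ g_N^{\,t}\,d\mu .
\end{equation*}
We claim that $\Lambda_{N,t}(A_0,B_0)\to0$ as $\min(N,t)\to\infty$, whenever $A_0,B_0\in L^2(\mu)$ vanish on $P\times\T$ and $\overline{B}_0=0$.

The claim implies the theorem. Indeed, let $A_0$ and $B_0$ be equal to $A$ and $B-\overline B$ outside $P\times\T$, and to zero on it. The integral in the theorem differs from $\Lambda_{N,t}(A_0,B_0)$ by the integral of a function bounded by $2$ over a set of measure at most $2p+\delta$.

To prove the claim, note that $|\Lambda_{N,t}(A_0,B_0)|\le\|A_0\|_2\|B_0\|_2$. By density we may assume that
\begin{equation*}
A_0(x,y)=\alpha(x)e(ky),\qquad B_0(x,y)=\beta(x)e(ly),\qquad l\ne0,
\end{equation*}
with $\alpha,\beta$ as above. The functions $B_0\circ R^t$ are finite in number and have the same form as $B_0$. So we may also omit the factor $R^t$ from $g_N^{\,t}$.

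Now we change variables by $K_N$. Outside $P\times\T$ we have $K_N=h_N$ and $\rho=1$. Hence the quantity to be estimated is
\begin{equation*}
\int_{\T^2\setminus Z_s}\alpha(x)\,e(kN\Omega(x))\,\beta_N(x_s)\,e((k+l)y)\,dx\,dy .
\end{equation*}
The integrand vanishes unless $x$ is in a gap $J$ and $x_s\in J_n$ for some $n\ge0$.

Consider first the points with $n=0$. By (\ref{eq:cross}) they form the set $E_s\times\T$, which is disjoint from $Z_s$, and on it $x_s=x+s$. The integral in $y$ vanishes unless $k=-l$. If $k=-l$, we obtain the integral of Lemma \ref{lem:before}, which tends to zero.

By (\ref{eq:cross}) and the definition of $Z_s$, the points with $n\ge1$ contribute
\begin{equation*}
\int_{\T\setminus P}\alpha(x)\,e(kN\Omega(x))\Big(\int_{\T\setminus P'}e((k+l)y)\,\Xi_{N,s,x}(\tau(y))\,dy\Big)dx .
\end{equation*}
The derivative $\tau'$ has finitely many zeros outside $P'$. So the image under $\tau$ of the complex measure $1_{\T\setminus P'}(y)\,e((k+l)y)\,dy$ has a density $\Gamma\in L^1([1/2,3/2])$, which does not depend on $N$, $s$ or $x$. The inner integral equals $\int\Gamma\,\Xi_{N,s,x}$. By Lemma \ref{lem:after} it is bounded and tends to zero for every $x$. Dominated convergence proves the claim.
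\end{proof}

We also need to know that the drift distributes every orbit almost uniformly.

\begin{proposition}\label{prop:meas}
Let $B$ be continuous with $|B|\le1$. For all large $N$, every probability measure $\nu$ invariant under $g_N^{\,q'}$ satisfies $|\nu(B)-\mu(B)|<5p$.
\end{proposition}

\begin{proof}
Let $\nu$ be a weak limit of such measures $\nu_N$, along a sequence $N\to\infty$. By compactness it suffices to show that $|\nu(B)-\mu(B)|\le4p$.

Let $\zeta=(1/\rho)\circ V^{-1}$ be the first component of $Y$. It equals $1$ outside the support of $\chi$, so $w\,\partial_y\zeta=0$. For a smooth function $\phi$ of $x$ alone we therefore have
\begin{equation*}
X_N\phi=\frac1N\,\zeta\phi',\qquad X_N(X_N\phi)=\frac1{N^2}\,Y(\zeta\phi').
\end{equation*}
Since $R^{q'}=\mathrm{id}$, the map $g_N^{\,q'}$ is the time $q'$ map of $X_N$. By Taylor's formula,
\begin{equation*}
\phi\circ g_N^{\,q'}-\phi=\frac{q'}N\,\zeta\phi'+O(N^{-2})
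\end{equation*}
uniformly on $\T^2$. Integrating against $\nu_N$, multiplying by $N$ and passing to the limit gives $\nu(\zeta\phi')=0$ for all $\phi$. Hence the projection of $\zeta\nu$ on the first coordinate is $\kappa$ times Lebesgue measure, where $\kappa=\nu(\zeta)\ge1/(1+p)\ge1-p$. In particular, on $\T\setminus P$ the projection of $\nu$ itself is $\kappa$ times Lebesgue measure.

The measure $\nu$ is invariant under $g^{q'}(x,y)=(x,y+q'w(x))$. The number $q'w(x)$ is irrational for all but countably many $x\notin P$. So the conditional measure of $\nu$ on $\{x\}\times\T$ is Lebesgue measure for almost every $x\notin P$. Thus $\nu=\kappa\mu$ on $(\T\setminus P)\times\T$.

It follows that both $\nu$ and $\mu$ dominate the restriction of $(1-p)\mu$ to this set, whose mass is $(1-p)^2\ge1-2p$. This gives $|\nu(B)-\mu(B)|\le4p$.
\end{proof}

\section{A minimal mixing diffeomorphism}\label{sec:limit}

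We now repeat the perturbation and pass to the limit.

\begin{theorem}\label{thm:main}
Every open set $\cU_0\subset\cD$ which meets $\cA$ contains a minimal, uniquely ergodic and mixing diffeomorphism $f\in\cA$.
\end{theorem}

\begin{proof}
Let $B_1,B_2,\dots$ be dense in the unit ball of the space of real continuous functions on $\T^2$. Put
\begin{equation*}
\delta_n=\frac1{n+3},\qquad\Cor_{ij}(f,t)=\big|\mu(B_i\cdot B_j\circ f^t)-\mu(B_i)\mu(B_j)\big| .
\end{equation*}
We construct maps $f_n=H_ng^{(n)}H_n^{-1}\in\cU_{n-1}$, where $\cU_{n-1}$ is open, $H_n\in\cD$, and $g^{(n)}$ is a twist. Its profile is a $q_n$-profile whose plateau $P_n$ has measure
\begin{equation*}
p_n\in[\delta_n,2\delta_n].
\end{equation*}
Lemma \ref{lem:twist} provides $f_1$.

Suppose that $f_n$ is given. Let $\lambda_{n,x}$ be the image under $H_n$ of Lebesgue measure on the circle $\{x\}\times\T$. It is invariant under $f_n^{\,q_n}$. Put $C_n=H_n(P_n\times\T)$, and choose a continuous function $\varphi_n$ with
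\begin{equation*}
1_{C_n}\le\varphi_n\le1,\qquad\mu(\varphi_n)\le2p_n .
\end{equation*}
The sets $C_n$ and the functions $\varphi_n$ are needed only for Theorem B.

Apply the construction of Section \ref{sec:twist} to $g^{(n)}$ with $\delta=\delta_{n+1}$. Let $q_{n+1}=q'$, and put $f_{n,N}=H_n(g^{(n)})_NH_n^{-1}$. We will take $f_{n+1}=f_{n,N_n}$, after three preliminary steps.

\smallskip
\emph{Invariant measures.} By Proposition \ref{prop:meas}, for all large $N$ every probability measure $\nu$ invariant under $f_{n,N}^{\,q_{n+1}}$ satisfies
\begin{equation}\tag{$E_n$}
|\nu(B)-\mu(B)|<5p_n\qquad\text{for }B\in\{B_1,\dots,B_n,\varphi_1,\dots,\varphi_n\}.
\end{equation}

\smallskip
\emph{Correlations.} Put $t_1=1$. If $n\ge2$, the property $(E_{n-1})$ of $f_n$ applies to each $\lambda_{n,x}$. It gives
\begin{equation*}
\big|\overline{B_j\circ H_n}-\mu(B_j)\big|<5p_{n-1}\qquad\text{for }j\le n-1 .
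\end{equation*}
Together with Theorem \ref{thm:windows}, applied to $B_i\circ H_n$ and $B_j\circ H_n$, this yields
\begin{equation*}
\limsup_{\min(N,t)\to\infty}\Cor_{ij}(f_{n,N},t)\le4p_n+2\delta_{n+1}+5p_{n-1}<20\,\delta_{n-1}
\end{equation*}
for $i,j\le n-1$. So there is an integer $t_n>t_{n-1}$, \emph{independent of $N$}, such that for all large $N$
\begin{equation}\tag{$M_n$}
\Cor_{ij}(f_{n,N},t)<20\,\delta_{n-1}\qquad\text{for all }t\ge t_n\text{ and }i,j\le n-1 .
\end{equation}

\smallskip
\emph{The neighbourhood.} Choose an open neighbourhood $\cU_n$ of $f_n$, of diameter less than $2^{-n}$ and with closure contained in $\cU_{n-1}$, such that every $f\in\cU_n$ has the following properties.
\begin{enumerate}
\item[(a)] If $n\ge2$, every $f$-invariant probability measure $\nu$ satisfies $|\nu(B_i)-\mu(B_i)|<5p_{n-1}$ for $i\le n-1$.
\item[(b)] If $n\ge3$, then $\Cor_{ij}(f,t)<20\,\delta_{n-2}$ for $t_{n-1}\le t\le t_n$ and $i,j\le n-2$.
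\item[(c)] For $U=B_i1_{C_n}$ with $i\le n$, and for $0\le j<n^4$, we have $\|U\circ f^{jq_{n+1}}-U\|_2<n^{-2}$.
\end{enumerate}
These conditions are open by Lemma \ref{lem:open}. The map $f_n$ satisfies (a) by $(E_{n-1})$ and (b) by $(M_{n-1})$. It satisfies (c) because $f_n^{\,q_{n+1}}$ is the identity on $C_n$. So $\cU_n$ exists.

\smallskip
Now choose an admissible $N_n$ so large that $(E_n)$ holds, that $(M_n)$ holds if $n\ge2$, and that $f_{n+1}=f_{n,N_n}$ belongs to $\cU_n$. The last requirement can be met by Proposition \ref{prop:close}. By Proposition \ref{prop:swap}, the map $f_{n+1}$ has the required form with $H_{n+1}=H_nG_{N_n}$. This completes the induction.

The sequence $f_n$ converges in $\cD$ to a map $f$ which lies in every $\cU_n$. Each $f_n$ is in $\cA$ by Lemma \ref{lem:twist}, so $f\in\cA$.

Since $p_n\to0$, property (a) shows that every $f$-invariant probability measure agrees with $\mu$ on all the $B_i$. Hence $f$ is uniquely ergodic. Every nonempty closed invariant set carries an invariant probability measure, and $\mu$ has full support. Hence $f$ is minimal.

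The windows $[t_{n-1},t_n]$ cover all large times. So (b) gives $\Cor_{ij}(f,t)\to0$ as $t\to\infty$, for all $i$ and $j$. The span of the $B_i$ is dense in $L^2(\mu)$, and therefore $f$ is mixing.
\end{proof}

\section{Spectrum and arithmetical properties}\label{sec:spec}

In this section $f$ is the map just constructed. The plateaus are small enough to allow mixing, but the sum of their measures diverges. Fayad \cite{F2} showed that localized periodic approximations of this kind force singular spectrum. The following proof adapts his idea.

\begin{theorem}\label{thm:sing}
The operator $U\mapsto U\circ f$ on $L^2(\mu)$ has purely singular spectrum.
\end{theorem}

\begin{proof}
We first show that the functions
\begin{equation*}
F_M=\frac{\sum_{n\le M}1_{C_n}}{\sum_{n\le M}p_n}
\end{equation*}
converge weakly to $1$ in $L^2(\mu)$. The restriction of $\mu$ to $C_m$ is $\int_{P_m}\lambda_{m,x}\,dx$, and $(E_{m-1})$ applies to every $\lambda_{m,x}$. So for $n<m$
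\begin{equation*}
\mu(C_n\cap C_m)\le\int_{C_m}\varphi_n\,d\mu\le p_m(2p_n+5p_{m-1})\le12\,p_np_m ,
\end{equation*}
where we used $p_{m-1}\le2\delta_{m-1}\le2p_n$. Hence $\|F_M\|_2^2\le12+1/p_1$. In the same way, for $i<m$,
\begin{equation*}
\Big|\int_{C_m}B_i\,d\mu-p_m\,\mu(B_i)\Big|\le5p_{m-1}p_m .
\end{equation*}
Since $p_m\to0$ and $\sum p_m=\infty$, this gives $\mu(F_MB_i)\to\mu(B_i)$ for every $i$. The weak convergence follows.

Suppose now that the spectrum has an absolutely continuous part. Applying a spectral projection and rescaling, we find $v\ne0$ in $L^2(\mu)$ whose spectral measure is dominated by Lebesgue measure on $\T$. Then $\|v\|_2\le1$, and for all integers $k,D\ge1$
\begin{equation*}
\Big\|\frac1D\sum_{j=0}^{D-1}v\circ f^{-jk}\Big\|_2^2\le\int_\T\Big|\frac1D\sum_{j=0}^{D-1}e(jkz)\Big|^2dz=\frac1D .
\end{equation*}
Take $k=q_{n+1}$, $D=n^4$ and $U=B_i1_{C_n}$ with $n\ge i$. By (c),
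\begin{equation*}
|\langle v,U\rangle|\le\Big|\Big\langle v,\frac1D\sum_{j=0}^{D-1}U\circ f^{jk}\Big\rangle\Big|+\frac1{n^2}\le\frac2{n^2}.
\end{equation*}
So the series $\sum_n\langle v,B_i1_{C_n}\rangle$ converges. Since $\sum p_n=\infty$, we get $\langle vB_i,F_M\rangle\to0$. The weak convergence of $F_M$ then gives $\langle v,B_i\rangle=0$ for every $i$. Thus $v=0$, a contradiction.
\end{proof}

The proof of Theorem \ref{thm:main} imposes only lower bounds on the admissible integers $N_n$. We use this freedom to control the rotation vector.

\begin{theorem}\label{thm:rot}
Let $\psi:\mathbb{N}\to(0,\infty)$. If the $N_n$ grow fast enough, then $\rot(f)$ is represented by a vector $r\in\R^2$ such that $k\cdot r\notin\Z$ for all $k\in\Z^2\setminus\{0\}$, and $\operatorname{dist}(Dr,\Z^2)<\psi(D)$ for infinitely many integers $D$.
\end{theorem}

\begin{proof}
Put $v_n=L_{H_n}(1,0)$. By Proposition \ref{prop:swap} we have $v_{n+1}=L_{H_n}(0,1)$. So $v_n$ and $v_{n+1}$ form a basis of $\Z^2$. By (\ref{eq:rotconj}), Lemma \ref{lem:twist} and Proposition \ref{prop:close}, the vectors $\rot(f_n)$ have representatives $r_n\in\Q^2$ with
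\begin{equation*}
r_{n+1}=r_n+\frac{v_n}{N_n}.
\end{equation*}
Both $r_n$ and $v_n$ are known before $N_n$ is chosen. Take increasing positive integers $D_n$ with $D_nr_n\in\Z^2$. Put $\epsilon_0=1$ and
\begin{equation*}
\epsilon_n=\min\Big\{\frac{\epsilon_{n-1}}2,\ \frac{\psi(D_n)}{3D_n},\ \frac1{nD_n}\Big\},
\end{equation*}
and require that $|v_n|/N_n\le\epsilon_n$. Then $r_n$ converges to a representative $r$ of $\rot(f)$, and $|r-r_n|\le2\epsilon_n$. In particular $\operatorname{dist}(D_nr,\Z^2)<\psi(D_n)$ for all $n$.

Suppose that $k\in\Z^2$ and $k\cdot r\in\Z$. Then $k\cdot(r-r_n)$ belongs to $\frac1{D_n}\Z$ and has absolute value at most $2|k|/(nD_n)$. So it vanishes for all large $n$. Taking differences, $k\cdot v_n=0$ for all large $n$. Since consecutive vectors $v_n$ form a basis, $k=0$.
\end{proof}

\begin{remark}
The construction uses functions which vanish on intervals, so it says nothing about real analytic diffeomorphisms. It also uses a drift across all the invariant circles, which has no area preserving analogue on the disc. Both of these cases are left open here.
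\end{remark}

\section{Appendix}

We prove the version of the Riemann--Lebesgue lemma used in Section \ref{sec:windows}.

\begin{proposition}\label{prop:osc}
Let $S$ be a compact interval. Suppose that real functions $\phi_j$ converge to $\phi$ in $C^1(S)$, that $A_j\to A$ in $L^1(S)$, and that $\lambda_j$ are real numbers with $|\lambda_j|\to\infty$. If $\phi'\ne0$ almost everywhere on $\{A\ne0\}$, then
\begin{equation*}
\lim_{j\to\infty}\int_SA_j(x)\,e(\lambda_j\phi_j(x))\,dx=0 .
\end{equation*}
\end{proposition}

\begin{proof}
We may replace $A_j$ by $A$. The function $A$ vanishes almost everywhere outside the relatively open set $\{\phi'\ne0\}$. So it is a limit in $L^1$ of linear combinations of indicators of compact intervals contained in this set. It is therefore enough to treat $A=1_{S'}$, where $S'$ is such an interval.

For large $j$, the function $\phi_j$ is monotone on $S'$ and $|\phi_j'|$ is bounded below there, uniformly in $j$. Let $m_j$ and $m$ be the densities of the images of Lebesgue measure on $S'$ under $\phi_j$ and $\phi$. The $m_j$ are uniformly bounded, are supported in a fixed compact set, and converge to $m$ almost everywhere. Hence they converge to $m$ in $L^1(\R)$, and
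\begin{equation*}
\Big|\int_{S'}e(\lambda_j\phi_j(x))\,dx\Big|\le\|m_j-m\|_1+\Big|\int_\R m(z)\,e(\lambda_jz)\,dz\Big|\longrightarrow0
\end{equation*}
by the usual Riemann--Lebesgue lemma.
\end{proof}

\end{document}
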